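# Maximal and whiskered tori in the planetary problem with arbitrary senses of revolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the spatial planetary problem with any number of planets, any mass ratios, and any choice of prograde and retrograde orbits. We prove that maximal and whiskered tori co-exist near every circular co-planar configuration. For *every* choice of small initial eccentricities and inclinations, and of the phases, most semi-major axes give quasi-periodic motion. No relation between the size of the masses and that of the eccentricities is required. For three bodies, away from a null set of axes, the exceptional set is smaller than any prescribed power of these two parameters.

## I. Introduction

Poincaré [16] expected stable and unstable motions of the three-body problem to lie side by side. In KAM theory, this becomes the question whether one region of phase space contains both maximal and whiskered tori.

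Pinzari [13] studied it for two planets, the outer one retrograde and carrying the smaller angular momentum. Let $\mu$ be the size of the planetary masses and $\varepsilon$ that of the eccentricities and inclinations. Her theorem says that, if the ratio of the semi-major axes is small and $\mu<\varepsilon^6(\log\varepsilon^{-1})^{-c}$, then maximal tori fill a proportion $1-O(\sqrt\varepsilon)$ of the region. She conjectured that whiskered tori are present too. Pinzari and Liu [15] proved this, for the same configuration and a small ratio of the axes.

We remove the restrictions on the number of planets, the senses of revolution, the mass ratios and the spacing, as well as the relation between $\mu$ and $\varepsilon$. The precise statements are Theorems III.2 and IV.1.

**Theorem.** *Consider $N\ge2$ planets, with arbitrary mass ratios and senses of revolution.*

*(a) Fix $s\ge2$ and $\eta>0$. Let the semi-major axes range in a compact set avoiding a certain closed null set. For every choice of initial phases, and of initial eccentricities and inclinations at most $\varepsilon$, the motion is quasi-periodic, except for a set of axes of measure*
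$$O\big((\mu+\varepsilon)^s\big)\quad\text{if }N=2,\qquad O\big(\mu^{1-\eta}+\varepsilon^s\big)\quad\text{if }N\ge3 .$$
*The same bounds hold for the proportion of phase space not covered by maximal tori.*

*(b) Every neighbourhood of every circular co-planar configuration with distinct radii contains, for all small $\mu$, both a positive measure set of maximal tori and whiskered tori.*

The proof has four ingredients.

- A retrograde planet is described by a negative action, as in [13, Proposition III.1]. All $2^N$ senses of revolution then lie in one connected complex domain, so non-degeneracy passes from one to all.
- The KAM iteration follows a prescribed family of initial data, in Cartesian secular coordinates. It is therefore uniform down to zero eccentricities.
- A maximum principle carries non-degeneracy very close to the mean-motion resonances. This gives the exponent $1-\eta$.
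- The whiskered tori arise at inclination-type mean-motion resonances, whose leading coefficient never vanishes.

Two questions remain open here. For $N\ge3$, the resonances among three mean motions suggest that the exponent of $\mu$ cannot exceed $1$, but we prove no lower bound. Nor do we prove that the whiskers intersect transversally.

We close with the related literature. For prograde planets, maximal tori were constructed by Arnold [1] and Robutel [18] for $N=2$. The general case is due to Herman and Féjoz [7]; see also [6]. Chierchia and Pinzari [4] obtained the proportion $1-O(\sqrt\varepsilon)$ for well-spaced prograde planets. The abstract theorem of [15] gives $1-O(\varepsilon^{s-3/2})$ when $\mu<\varepsilon^{2s+2}(\log\varepsilon^{-1})^{-c}$. Following [3], the condition on $\mu$ can be relaxed to a logarithmic one, which still excludes $\varepsilon\to0$ at fixed $\mu$.

Large eccentricities in hierarchical regimes, which we do not treat, are studied in [14] and, with retrograde three-body motions, in [12]. Parabolic whiskered tori at infinity are found in [2]. The whiskered tori of [15] come from a secular instability. Ours come from the break-up of resonant tori, a mechanism due to Poincaré and Treshchev [20]; see also [8]. The use of higher-order non-degeneracy follows Rüssmann [19] and Herman–Féjoz [7].

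## II. Set up

Let the masses be $m_0,\mu m_1,\dots,\mu m_N$, with the $m_j>0$ fixed. In rescaled heliocentric coordinates,
$$H=\sum_j\Big(\frac{|y_j|^2}{2m_j}-\frac{m_0m_j}{|x_j|}\Big)+\mu f,\qquad f=\frac{|\sum_jy_j|^2}{2m_0}-\sum_{i<j}\frac{m_im_j}{|x_i-x_j|}.$$
This is the usual Hamiltonian, with the $\mu$-dependence of the reduced masses moved into the perturbation. Integer vectors carry the $\ell^1$ norm. Points and functions carry the sup norm.

### A. Signed Poincaré coordinates

Let a prograde planet have semi-major axis $a_j$, eccentricity $e$, inclination $\iota$, mean longitude $\lambda_j$, and longitudes $\varpi,\zeta$ of the perihelion and the node. Put
$$\Lambda_j=m_j\sqrt{m_0a_j},\quad u_j=\big(1-\sqrt{1-e^2}\big)^{1/2}e^{i\varpi},\quad v_j=\big(\sqrt{1-e^2}\,(1-\cos\iota)\big)^{1/2}e^{i\zeta}.$$
For a retrograde planet, use the elements of $(x_j,-y_j)$ and change the sign of $\Lambda_j$. Write $z=(u,v)\in\mathbb C^{2N}$.

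Time reversal is antisymplectic. Hence, for all signs, the symplectic form is the differential of
$$\sum_j\Lambda_j\Big(d\lambda_j+\tfrac i2\big(\bar u_jdu_j-u_jd\bar u_j+\bar v_jdv_j-v_jd\bar v_j\big)\Big).$$
Moreover $x_j=a_j\,\xi(\lambda_j,u_j,v_j)$, with one analytic function $\xi$ for both signs. The Keplerian part and the mean motions are
$$h=-\sum_j\frac{m_0^2m_j^3}{2\Lambda_j^2},\qquad \nu_j=\frac{m_0^2m_j^3}{\Lambda_j^3}.$$

We put $a_j=\Lambda_j^2/(m_0m_j^2)$ also for complex $\Lambda$, and define
$$\mathcal A_{\mathbb C}=\{\Lambda\in\mathbb C^N:0<|a_1|<\dots<|a_N|\},\qquad \mathcal A=\mathcal A_{\mathbb C}\cap\mathbb R^N .$$
The set $\mathcal A$ has $2^N$ components, one for each choice of senses, whereas $\mathcal A_{\mathbb C}$ is connected.

The total angular momentum $\mathbf C$ satisfies $\mathbf C_1+i\mathbf C_2=-i\sqrt2\sum\Lambda_jv_j+O(|z|^3)$ and $\mathbf C_3=\sum\Lambda_j+O(|z|^2)$. Every motion is a rotated copy of a motion in $V=\{\mathbf C_1=\mathbf C_2=0\}$. Fixing $\mathbf C_3$ in $V$ and dividing by rotations gives the *reduced system*, with $3N-2$ degrees of freedom.

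- A *maximal torus* is an analytic invariant Lagrangian torus of the reduced system, with Diophantine linear flow.
- A *whiskered torus* is an analytic invariant $(3N-3)$-torus of the reduced system, with Diophantine linear flow, along which the linearized flow splits into a contracting line, an expanding line, and a complement with at most linear growth.

By the stable manifold theorem [9], a whiskered torus has stable and unstable manifolds of dimension $3N-2$.

### B. Secular coordinates

Define the Laplace coefficients by $(1-2\alpha\cos t+\alpha^2)^{-\sigma}=\frac12\sum_k b_\sigma^{(k)}(\alpha)e^{ikt}$. For $i<j$ and $\alpha=a_i/a_j$, put
$$A_{ij}=\frac{m_im_j\,\alpha}{4a_j}\,b^{(1)}_{3/2}(\alpha),\qquad B_{ij}=\frac{m_im_j\,\alpha}{4a_j}\,b^{(2)}_{3/2}(\alpha).$$
On $\mathcal A$ one has $0<B_{ij}<A_{ij}$ (see [7]). The $\lambda$-average of $f$ depends on the ellipses only, and not on their orientation. So the Laplace–Lagrange expansion holds for all signs:
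$$f^{\rm av}=f_0(\Lambda)-\bar u\cdot Q_hu+\bar v\cdot Q_vv+O(|z|^4),$$
where
$$\bar u\cdot Q_hu=\sum_{i<j}\big(A_{ij}(|u_i|^2+|u_j|^2)-2B_{ij}\operatorname{Re}u_i\bar u_j\big),\qquad \bar v\cdot Q_vv=\sum_{i<j}A_{ij}|v_i-v_j|^2 .$$
All Taylor coefficients of $f^{\rm av}$ are holomorphic on $\mathcal A_{\mathbb C}$, since the Laplace coefficients are holomorphic for $|\alpha|<1$.

Let $D=\operatorname{diag}\Lambda$ and $W=\{v:\sum\Lambda_jv_j=0\}$. The *secular frequencies* $\Omega=(\Omega_1,\dots,\Omega_{2N-1})$ are the $N$ horizontal eigenvalues, those of $D^{-1}Q_h$, and the $N-1$ vertical ones, those of $-D^{-1}Q_v|_W$.

On $\mathcal A$ the form $Q_h$ is positive definite. So is $Q_v|_W$ when $\sum\Lambda_j\ne0$. The frequencies are then real and non-zero, *whatever the signs of the $\Lambda_j$*. Taking traces gives Herman's resonance $\sum\Omega_j=0$.

Let $\Delta(\Lambda)$ be the product of $\sum\Lambda_j$ and the discriminant of $\prod(t-\Omega_j)$. It is holomorphic on $\mathcal A_{\mathbb C}$.

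We shall repeatedly use the following standard fact.

**Remark II.1.** A $\Lambda$-dependent family of symplectic maps of a ball becomes symplectic in all variables after a shift $\lambda\mapsto\lambda+\Theta(\Lambda,w)$, where $w$ is the variable in the ball. Indeed, the difference of the two Liouville forms is closed in $w$, hence equals $dS+\Theta\cdot d\Lambda$. The shift is controlled by the $\Lambda$-derivatives of the family and inherits its symmetries. It is $O(|w|^2)$ if the origin is fixed.

**Proposition II.1.** *Near any $\Lambda\in\mathcal A$ with $\Delta\ne0$, and near $z=0$, the manifold $V$ has analytic coordinates $(\Lambda,\lambda,w)$, with $w=(p,q)\in\mathbb C^{2N-1}\times\mathbb C^{2N-1}$, such that:*

1. *the symplectic form is $d\Lambda\wedge d\lambda+i\,dp\wedge dq$, and real points have $q_j=\pm\bar p_j$;*
2. *$\lambda$ differs from the mean longitudes by a function of $(\Lambda,w)$ which is $O(|w|^2)$;*
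3. *rotation by $g$ about the vertical acts by $(\lambda_j,p_j,q_j)\mapsto(\lambda_j+g,e^{ig}p_j,e^{-ig}q_j)$;*
4. *$f^{\rm av}=f_0+\Omega\cdot I+O(|w|^4)$, where $I_j=p_jq_j$.*

*Proof.* Treat $z$ and $\bar z$ as independent. Normalize the horizontal and vertical eigenvectors by $e^j\cdot De^j=-1$, so that each is real or purely imaginary. The formulae $z=\sum p_je^j$, $\bar z=\sum q_je^j$ give symplectic coordinates on $\mathbb C^N\times W$ which diagonalize the quadratic part.

For fixed $\Lambda$, the manifold $V$ is a graph of size $O(|w|^3)$ over this space, in the direction $v=(1,\dots,1)$. This direction is $D$-orthogonal to $W$, so the induced form is $i\,dp\wedge dq+O(|w|^4)$. Moser's proof of Darboux's theorem removes the error by an equivariant map $w+O(|w|^5)$, analytic in $\Lambda$. Remark II.1 completes the construction. ∎

## III. Full dimensional quasi-periodic motions

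### A. Analytical tools

#### 1. D'Alembert rules

Put $d=3N-1$ and $J=(\Lambda,I)$. These actions generate a torus action $\mathcal R_\vartheta$, $\vartheta\in\mathbb T^d$, which translates $\lambda$ and rotates each pair $(p_j,q_j)$.

A function splits into *harmonics* $F_k$, with $F_k\circ\mathcal R_\vartheta=e^{ik\cdot\vartheta}F_k$. We write $k=(k',k'')\in\mathbb Z^N\times\mathbb Z^{2N-1}$, and $[F]_M=\sum_{k\in M}F_k$ for a lattice $M$.

Rotation invariance means that all harmonics lie in
$$\mathcal Z=\Big\{k\in\mathbb Z^d:\ \sum k_j=0\Big\}.$$
Consequently,
$$\text{the coefficient of }e^{ik'\cdot\lambda}\text{ is }O\big(|w|^{|\sum k'_j|}\big).\tag{1}$$
All transformations below commute with rotations, so (1) persists. In $f$ itself, only vectors $k'$ with at most two non-zero entries occur.

#### 2. Non-resonance and torsion

Let $\frac12I\cdot T(\Lambda)I$ be the $\mathcal R$-average of the quartic part of $f^{\rm av}$. This is the matrix of second-order Birkhoff invariants, which do not depend on the coordinates (cf. [5]). We use one result of Chierchia and Pinzari [4, Section 8]: *for prograde planets with any masses, $\det T\neq0$ on an open set of well-spaced semi-major axes.*

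**Proposition III.1.** *We have $\Delta\not\equiv0$. On every ball in $\mathcal A\setminus\{\Delta=0\}$:*

*(i) the only linear relations with constant coefficients among $\nu_1,\dots,\nu_N,\Omega_1,\dots,\Omega_{2N-1}$ are the multiples of $\sum\Omega_j=0$;*

*(ii) $\det T\not\equiv0$.*

*Proof.* If $\Delta\not\equiv0$, the set $\mathcal A_{\mathbb C}\setminus\{\Delta=0\}$ is connected. Eigenvalues, and relations among them, continue analytically along paths in it. So it suffices to prove (i) on one open set; this also shows that the $\Omega_j$ are distinct there, hence $\Delta\not\equiv0$. For prograde planets (i) is due to Herman and Féjoz [7]. Here is a short proof.

Take all $\Lambda_j>0$ and let $\Lambda_1=t\to0$. Then $\sum_jA_{1j}=St^4+O(t^8)$ with $S>0$, and $B_{1j}=O(t^6)$.

For $N=2$, the trace and the determinant show that the horizontal frequencies have exact orders $t^3$ and $t^4$. Since $\nu_1\asymp t^{-3}$ and $\nu_2\asymp1$, these four functions are independent. This is (i).

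For $N\ge3$, argue by induction. The frequencies are those of the planets $2,\dots,N$, up to $O(t^3)$, together with a new horizontal one $\sigma$ and a new vertical one $\varsigma$. Comparing the determinants of $D^{-1}Q_h$ for the two systems gives
$$\sigma=St^3+O(t^6).$$
All principal cofactors of $Q_v$ have a common value $\tau$, and the product of the non-zero eigenvalues of $D^{-1}Q_v$ is $\tau\sum\Lambda_j/\prod\Lambda_j$. Also $\tau=St^4\tau'+O(t^8)$, where $\tau'$ refers to the smaller system. Therefore
$$\varsigma=-St^3\Big(1+\frac{t}{\Lambda_2+\dots+\Lambda_N}\Big)+O(t^6).$$
In any relation, the coefficient of $\nu_1$ must vanish. Let $t\to0$ and use the induction hypothesis. After subtracting a multiple of Herman's relation, only $\sigma$ and $\varsigma$ remain, and they are independent. This proves (i).

For (ii), note that $(1,\dots,1)\in\ker Q_v$. By the proof of Proposition II.1, $T$ is then a polynomial in the eigenvectors $e^j$ and the quartic coefficients of $f^{\rm av}$ in $z$. Its determinant is unchanged when the $e^j$ are permuted or change sign. So $\det T$ is holomorphic on $\mathcal A_{\mathbb C}\setminus\{\Delta=0\}$. It is not identically zero by [4], and hence cannot vanish on a real ball. ∎

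#### 3. Normal forms

Here and in the next subsection, the numbers of pairs $(\Lambda_j,\lambda_j)$ and $(p_j,q_j)$ are arbitrary, with total $d$. One pair may be *hyperbolic*: its real points have $p_j$ real and $q_j$ imaginary. "Real" always refers to these real points.

An $\mathcal R$-invariant function $h$ has an invariant holomorphic frequency $\omega=\partial_Jh$. Its components are $\partial_{\Lambda_j}h$ and $q_j^{-1}\partial_{p_j}h$. The hyperbolic component is imaginary at real points.

The first lemma is Birkhoff's theorem with parameters (see [10]).

**Lemma III.1.** *Let $F(w)$ be holomorphic and bounded on a ball about $0$, without linear terms and with harmonics in a lattice. Let its quadratic part be close to $\Omega\cdot I$, where $k\cdot\Omega\ne0$ for all $k$ in the lattice with $0<|k|\le n$. Then, on a smaller ball, a symplectic map $\phi$ fixing $0$ gives*
$$F\circ\phi=\mathcal N(I)+O(|w|^{n+1}),$$
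*with $\mathcal N$ a polynomial. Both $\phi$ and $\mathcal N$ depend holomorphically on the $n$-jet of $F$, and they respect reality and the lattice. If $F$ is a function of $I$, then $\phi=\mathrm{id}$.*

The second is a version of the normal form lemma of [17]. We need it on two kinds of domain, with widths at most $1$.

(a) Let $\mathcal T$ be a union of real $\mathcal R$-orbits with $|w|\le1$. Put
$$U=U(\mathcal T,\rho,\sigma)=\{\mathcal R_\vartheta x:\ \operatorname{dist}(x,\mathcal T)<\rho,\ |\operatorname{Im}\vartheta|<\sigma\}$$
and $U'=U(\mathcal T,\rho/2,\sigma-\sigma')$. We take $G=0$ and any $\kappa\ge|f|/(\gamma\rho^2\sigma'^{2d})$.

(b) The torus acts on $\lambda$ only, $h=h(\Lambda)$, and $w$ may be absent. For a complex set $\mathcal D$, put
$$U=\{\operatorname{dist}(\Lambda,\mathcal D)<\rho,\ |\operatorname{Im}\lambda|<\sigma,\ |w|<R\},$$
with $\rho\le R^2$ and $\sigma$ fixed. The domain $U'$ has halved widths, and $\sigma'=\sigma/2$. We allow a term $G(\Lambda,w)$ and take any
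$$\kappa\ge\frac{|f|}{\gamma\rho}+\frac{|\partial_\Lambda G|+R^{-1}|\partial_wG|}{\gamma}.$$

**Lemma III.2.** *Let $h+G+f$ be holomorphic on $U$, with $h$ invariant and $f$ having harmonics in a lattice $\mathcal Z$. Let $M\subset\mathcal Z$ be a sublattice, and suppose that $|k\cdot\omega|\ge\gamma$ on $U$ for $k\in\mathcal Z\setminus M$, $|k|\le K$.*

*For every $n$ there is $C_n$ with the following property. If $C_n\kappa\le1$ and $K\sigma'\ge C_n\log\frac1{\kappa\sigma'}$, there is a symplectic map $\Phi$, with $\Phi^{\pm1}:U'\to U$, such that*
$$(h+G+f)\circ\Phi=h+G+[f]_M+g+f_*,$$
$$g=[g]_M,\qquad|g|\le C_n\kappa|f|,\qquad|f_*|\le C_n\kappa^n|f|.$$
*In case (a), $\Phi^{\pm1}$ move points by at most $C_n\kappa\rho$. In case (b), they move each variable by at most $C_n\kappa$ times its width. The construction is holomorphic in parameters and preserves reality and the rotational symmetries.*

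#### 4. A KAM theorem along a family of initial data

**Theorem III.1.** *Fix the dimensions and integers $\ell,A,B\ge1$. There are $L$ and $\delta_0$ such that the following holds for $\delta<\delta_0$.*

*Let $P$ be a compact set of real parameters. Let $X$ be a real holomorphic map from the complex $\delta^A$-neighbourhood of $P$ to phase space. Assume that $P$ and $X$ are bounded by $\delta^{-A}$, that $|w|\le\frac12$ on $X(P)$, and that the hyperbolic coordinates of $X$ vanish.*

*Let $h+f$ be real and holomorphic on the $\delta^A$-neighbourhood of the $\mathcal R$-orbits of $X(P)$. Let $h$ be invariant. Let $f$ have harmonics in a lattice $\mathcal Z$, which contains the hyperbolic unit vector if there is one. Assume that, for some weights $\langle k\rangle\ge|k|$ and all $k\in\mathcal Z\setminus\{0\}$,*

- *(K1) $|k\cdot\omega|\le\delta^{-A}\langle k\rangle$;*
- *(K2) $\max_{|\alpha|\le\ell}|\partial_t^\alpha\,k\cdot\omega(X(t))|\ge\delta^A\langle k\rangle$ for $t\in P$;*
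- *(K3) $|f|\le\delta^L$.*

*Then there is $P_\infty\subset P$ with $\operatorname{meas}(P\setminus P_\infty)\le\delta^B$. There are also points $X_\infty(t)$, $t\in P_\infty$, within $\delta$ of $X(t)$, and a Lipschitz map $\Psi$ on the union of their orbits, within $\delta$ of the identity, such that:*

*(i) $\Psi$ embeds each orbit analytically as an isotropic invariant torus with linear flow. The frequency is Diophantine on $\mathcal Z$, and $\Psi$ commutes with $\mathcal R_\vartheta$ for $\vartheta\perp\mathcal Z$.*

*(ii) If there is no hyperbolic pair, then $\Psi(X_\infty(t))=X(t)$.*

*(iii) If there is one, the linearized flow splits into a contracting line, an expanding line, and a complement with at most linear growth.*

No bound on $h$ is assumed beyond (K1). The weights will absorb the ratio $1/\mu$ of the two time scales.

#### 5. Non-degeneracy close to resonances

From now on $K=\log^2(1/\delta)$, and
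$$\mathfrak d(\nu)=\min\{|k\cdot\nu|:\ k\in\mathbb Z^N,\ 0<|k|\le K\}.$$

**Lemma III.3.** *Let $\mathcal O\subset\mathbb C^N$ be open and bounded, let $\mathcal O'\subset\mathcal O\cap\mathbb R^N$ be compact, and let $0<\theta<1$. Let $g^0$ be holomorphic on $\mathcal O$, with $|g^0|\le C$ and $\max_{|\alpha|\le\ell_0}|\partial^\alpha g^0|\ge1/C$ at real points. Let $g$ be holomorphic on $\{\nu\in\mathcal O:\mathfrak d(\nu)>\delta^{1+\theta}\}$, and satisfy $|g-g^0|\le C\delta^\theta$ there.*

*Then there are $\ell$ and $A$, depending only on $N,\theta,\ell_0$, such that for small $\delta$*
$$\max_{|\alpha|\le\ell}|\partial^\alpha g(\nu)|\ge\delta^A\qquad\text{whenever }\nu\in\mathcal O',\ \mathfrak d(\nu)\ge\delta .$$

Cauchy estimates alone do not give this, because the derivatives of $g-g^0$ may be very large. Lemmas III.2 and III.3 and Theorem III.1 are proved in the Appendix.

### B. Existence of quasi-periodic motions

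**Theorem III.2.** *Let $s\ge2$ be an integer and $0<\eta<\frac12$. Put*
$$E=(\mu+\varepsilon)^s\quad\text{if }N=2,\qquad E=\mu^{1-\eta}+\varepsilon^s\quad\text{if }N\ge3.$$
*There is a relatively closed null set $\Sigma\subset\mathcal A$ with the following property. For each compact $\mathcal K\subset\mathcal A\setminus\Sigma$ there are $C,c>0$ such that, for $0<\mu<c$ and $0\le\varepsilon<c$:*

*(i) For every $(\lambda,z)$ with $|z|\le\varepsilon$, the solution starting at $(\Lambda,\lambda,z)$ is quasi-periodic for all $\Lambda\in\mathcal K$ outside a set of measure at most $CE$.*

*(ii) The points of $\mathcal K\times\mathbb T^N\times\{|z|\le\varepsilon\}$ lie on maximal tori, outside a set of measure at most $CE\,\varepsilon^{4N}$.*

*Along these motions, $|z|$ and the oscillation of $\Lambda$ stay below $CE^c$.*

Since $\Sigma$ is closed and null, it follows that on *any* compact subset of $\mathcal A$ the exceptional proportions tend to zero as $(\mu,\varepsilon)\to(0,0)$ in an arbitrary way.

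*Proof.* Put $\delta=E$. As $s$ and $\eta$ are arbitrary, it suffices to obtain the bounds with $\delta K^N$ in place of $E$. Let
$$R=\delta^{1/(2s)},\qquad\theta=\min\{\eta/4,\ 1/(2s)\}.$$
Then $\mu+\varepsilon\le2R^2$ and $R\le\delta^\theta$. If $N\ge3$, also $\mu\le\delta^{1+\eta}$.

**Step 0: constants.** Fix a small closed ball in $\mathcal A\setminus\{\Delta=0\}$. Consider the functions $g^0=b'\cdot\nu+b''\cdot\Omega$, where $b=(b',b'')$ is real, has $\ell^1$ norm $1$, and satisfies $|\sum b_j''|\le\frac12$. By Proposition III.1(i), none of them vanishes identically. By compactness they satisfy the hypothesis of Lemma III.3, in the variable $\nu$, with a common $\ell_0$.

That lemma gives $\ell$ and $A$. We increase $A$ by $10$, and Theorem III.1 with $B=1$ gives $L$. Choose $n>2L/\theta$. Put $r=4s$ if $N\ge3$, and $r=4sL$ if $N=2$.

Remove from the ball the following resonances:

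- $k''\cdot\Omega=0$, with $\sum k''_j=0$ and $0<|k''|\le n$;
- $k'\cdot\nu=0$, with $k'\neq0$ having at most two non-zero entries and $|\sum k'_j|\le r$.

In the second family, $k'\cdot\nu=k_i(\nu_i-\nu_j)+(k_i+k_j)\nu_j$ and $\nu_i\ne\nu_j$. So only finitely many of these divisors can be small. We have therefore removed finitely many proper analytic subsets.

We prove the estimates in a neighbourhood of each remaining point. The union of all such neighbourhoods is open and of full measure in $\mathcal A$, and $\Sigma$ is its complement. So fix a small complex ball $\mathcal B$, with real centre, on which all the listed divisors are bounded away from zero.

**Step 1: averaging without small divisors.** The harmonics of $f$ with $k'\ne0$ and $|\sum k_j'|\le r$ are removed by the time-one flow of $\mu\chi$. Here $\chi$ is, up to sign, the sum of these harmonics divided by $ik'\cdot\nu$. The other oscillating harmonics are $O(|w|^r)$ by (1).

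If $N=2$, every $k'$ has at most two non-zero entries, so we can repeat this at the orders $\mu^2,\dots,\mu^r$.

We obtain a map $\Phi_1=\mathrm{id}+O(\mu)$, on a fixed complex domain, with
$$H\circ\Phi_1=h+\mu F(\Lambda,w)+\mu f_1,\qquad F=f^{\rm av}+O(\mu).$$
For $|w|<R$ we have $|f_1|\le C(\mu+\delta^2)$ if $N\ge3$, and $|f_1|\le C\delta^{2L}$ if $N=2$.

**Step 2: averaging with small divisors.** Let $\mathcal D$ be the set of complex $\Lambda\in\frac12\mathcal B$ with $\mathfrak d(\nu)>\delta^{1+\theta}$.

If $N\ge3$, apply Lemma III.2(b) to $h+\mu F+\mu f_1$, with
$$M=0,\qquad G=\mu F,\qquad\rho=\delta^{1+2\theta},\qquad\gamma=\tfrac12\delta^{1+\theta}.$$
We have $\mu|f_1|\le C\delta^{2+2\eta}$, $\mu\le\delta^{1+\eta}$ and $\partial_wF=O(|w|)$. So $\kappa=\delta^\theta$ is admissible, and we get $\Phi_2$ with
$$\mu^{-1}H\circ\Phi_1\circ\Phi_2=\mu^{-1}h+F_1(\Lambda,w)+O(\delta^{2L}),\qquad F_1=F+O(\delta).$$
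If $N=2$, this already holds on all of $\mathcal B$, with $\Phi_2=\mathrm{id}$ and $F_1=F$.

**Step 3: Birkhoff normal form.** Put $w=R\tilde w$. Since $\delta\le R^4$,
$$R^{-2}\big(F_1(\Lambda,R\tilde w)-F_1(\Lambda,0)\big)=\Omega\cdot\tilde I+O(R^2)\qquad\text{for }|\tilde w|<\tfrac12 .$$
Lemma III.1 and Remark II.1 give a map $\Phi_3$, after which the Hamiltonian is
$$\mu^{-1}h(\Lambda)+\mathcal N(\Lambda,I)+O(|w/R|^{n+1})+O(\delta^{2L}).\tag{2}$$
Here $\mathcal N$ is bounded and $\partial_I\mathcal N=\Omega+O(R^2)$. By Cauchy's estimate, $\mu\,\partial_\Lambda\mathcal N$ is $O(\mu/\rho)$ if $N\ge3$ and $O(\mu)$ if $N=2$. In both cases it is $O(\delta^\theta)$.

The shift of $\lambda$ in $\Phi_3$ need not be small. However, it is real, and it is $O(\delta^{-2})$ with first derivatives $O(\delta^{-4})$. So (2) holds on the complex $\delta^A$-neighbourhood of the real points used below.

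**Step 4: the family of initial data.** Fix $(\lambda,z)$ with $|z|\le\varepsilon$. Rotate the datum $(\Lambda,\lambda,z)$ by an angle $O(\varepsilon)$ so that $\mathbf C$ becomes vertical. Then apply $\Phi_1^{-1}$, $\Phi_2^{-1}$ and $\Phi_3^{-1}$ in turn.

The resulting point $X(\Lambda)$ is holomorphic on $\mathcal D$ and satisfies $|w|\le C\delta^\theta R$. Its $\Lambda$-component has moved by $O(\mu+\delta^\theta\rho)=o(\rho)$ if $N\ge3$, and by $O(\mu)$ if $N=2$. By the choice of $n$, the remainders in (2) satisfy (K3).

Take $\langle k\rangle=|k'|/\mu+|k''|$. The frequency in (2) is $\omega=(\nu/\mu+\partial_\Lambda\mathcal N,\ \partial_I\mathcal N)$, so (K1) holds. For $k\in\mathcal Z\setminus\{0\}$ we have, on $\mathcal D$,
$$\frac{k\cdot\omega(X(\Lambda))}{\langle k\rangle}=b'\cdot\nu+b''\cdot\Omega+O(\delta^\theta),\qquad b=\frac{(k'/\mu,\ k'')}{\langle k\rangle}.$$
Because $k\in\mathcal Z$, we have $|\sum b_j''|=|\sum k_j'|/\langle k\rangle\le\mu$. So $b$ is one of the vectors of Step 0. Lemma III.3 now gives (K2) on
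$$P=\{\Lambda\in\overline{\tfrac14\mathcal B}\cap\mathbb R^N:\ \mathfrak d(\nu)\ge\delta\}.$$
The condition $\mathfrak d\ge\delta$ excludes measure $O(\delta K^N)$. Theorem III.1 excludes at most $\delta$ more, and every remaining datum lies on an invariant torus. This proves (i).

For (ii) we may assume $\varepsilon>0$. Use all of $t=(\Lambda,\lambda,z/\varepsilon)$ as parameters; the hypotheses are checked in the same way. The torus through $X(t)$ has dimension $d$ unless some $p_j$ vanishes at $X_\infty(t)$. Those $t$ form a null set, because $\Psi$ is Lipschitz and $X$ is a submersion.

A $d$-dimensional torus so obtained is Lagrangian in $V$ and invariant under rotations, so $\mathbf C_3$ is constant on it. Its quotient is a maximal torus, since the reduced frequencies are the numbers $k\cdot\omega$ for $k$ in a basis of $\mathcal Z$.

The last assertion follows from the displacement bounds for the $\Phi_j$ and $\Psi$. ∎

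## IV. Whiskered tori

### A. A resonant coefficient

**Lemma IV.1.** *Let $k_1,k_2$ be odd, with $r=k_1+k_2\ge4$, and let $k^0=(k_1,k_2,0,\dots,0)$. At every $\Lambda\in\mathcal A\setminus\{\Delta=0\}$ there is a vertical mode $j$ for which the coefficient of $e^{ik^0\cdot\lambda}q_j^r$ in $f$ is not zero.*

*Proof.* The vertical eigenvectors and $(1,\dots,1)$ span $\mathbb C^N$. So some vertical eigenvector $e^j$ has $e^j_1\ne e^j_2$.

By (1), $r$ is the lowest degree accompanying $e^{ik^0\cdot\lambda}$. Hence only the linear part of the coordinate change matters, and we may set $u=\bar u=v=0$, $\bar v=q_je^j$. On a circular orbit,
$$\xi_1+i\xi_2=\big(1-\tfrac12v\bar v\big)e^{i\lambda}+\tfrac12v^2e^{-i\lambda},\qquad\xi_3=\sqrt{2-v\bar v}\;\frac{\bar ve^{i\lambda}-ve^{-i\lambda}}{2i}.$$
With $\alpha=a_1/a_2$, this gives
$$\frac{|x_1-x_2|^2}{a_2^2}=1+\alpha^2-2\alpha\cos(\lambda_1-\lambda_2)-\frac\alpha2(\bar v_1-\bar v_2)^2e^{i(\lambda_1+\lambda_2)}.$$
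Expand $1/|x_1-x_2|$ in powers of the last term. The required coefficient is a non-zero multiple of
$$(e_1^j-e_2^j)^r\;b^{((k_1-k_2)/2)}_{(r+1)/2}(\alpha),$$
and Laplace coefficients are positive. No other pair involves both $\lambda_1$ and $\lambda_2$. The kinetic part of $f$ has only harmonics with $|k_i|\le1$ on circular orbits, so it does not contribute. ∎

### B. Existence of whiskered tori

**Theorem IV.1.** *Every non-empty open subset of $\mathcal A$ contains a point $\Lambda^*$ with the following property. For all small $\mu$ there are whiskered tori on which*
$$|\Lambda-\Lambda^*|+|z|\le C\mu^{1/10}.$$

Together with Theorem III.2, this proves part (b) of the Theorem.

*Proof.* Put $\delta=\mu^{1/10}$. We write $O(\delta^\infty)$ for a remainder that can be made smaller than any prescribed power of $\delta$ by taking enough steps in Lemma III.2. Doing so does not change the exponents in the other estimates.

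**Step 0: the resonance.** By Proposition III.1, the open set contains a ball on which $\Delta\ne0$, $\det T\ne0$, and $k''\cdot\Omega\ne0$ whenever $\sum k_j''=0$ and $0<|k''|\le30$.

Ratios of coprime odd integers are dense, and $\nu_1/\nu_2\neq1$. So the ball meets a resonance $k^0\cdot\nu=0$ as in Lemma IV.1, with $k_1,k_2$ coprime and $r\ge40$. Choose $\Lambda^*$ on it such that
$$|k'\cdot\nu(\Lambda^*)|\ge c|k'|^{-\tau}\qquad\text{for }k'\notin\mathbb Zk^0 .$$
Almost every point of the resonance has this property for some $c,\tau$.

Let $j$ and $c_*\ne0$ be the mode and the coefficient given by Lemma IV.1 at $\Lambda^*$. Let $k^*\in\mathcal Z$ be the primitive vector which is the harmonic of $e^{ik^0\cdot\lambda}q_j^r$.

**Step 1: fast averaging.** Apply Lemma III.2(b) to $h+\mu f$, with
$$\mathcal D=\{\Lambda^*\},\qquad\rho=\gamma=\delta,\qquad M=\mathbb Zk^0,\qquad\kappa=C\delta^8,$$
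with $R$ fixed and $G=0$. Then $H/\mu$ becomes $h/\mu+[f]_M+O(\delta^8)+O(\delta^\infty)$, where the $O(\delta^8)$ term has $\lambda$-harmonics in $M$.

Apply Lemma III.1 with $n=30$ to the $\lambda$-average $f^{\rm av}+O(\delta^8)$ of the resonant part. This changes $w$ by $O(\delta^8|w|+|w|^3)$ and $\lambda$ by $O(|w|^2)$. For $|\Lambda-\Lambda^*|<\delta/8$ and $|w|\le C\delta$ we obtain
$$\mu^{-1}H=h_1(J)+E_0+E_1+O(\delta^\infty),\qquad h_1=\mu^{-1}h+\mathcal N .$$
Here $E_0=O(\delta^{30})$ is independent of $\lambda$. By (1), $E_1=O(\delta^r)$ and
$$[E_1]_{\mathbb Zk^*}=c_*e^{ik^0\cdot\lambda}q_j^r+\text{c.c.}+O(\delta^{r+1}).\tag{3}$$
Moreover $\partial_J\mathcal N=O(1)$, and
$$\partial_J^2h_1=\begin{pmatrix}\mu^{-1}h''+O(1)&O(1)\\O(1)&T(\Lambda^*)+O(\delta)\end{pmatrix}.\tag{4}$$
Since $h''$ is negative definite and $T(\Lambda^*)$ is invertible, this matrix has a bounded inverse.

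**Step 2: isolating a single resonance.** Let $I$ range in the cube $\delta^2\le|I_i|\le2\delta^2$, with the signs of real points. Since $k^0\cdot h''k^0<0$, the equation $k^*\cdot\partial_Jh_1=0$ has a solution $\Lambda(I)\in\Lambda^*+\mathbb Rk^0$. Both $\Lambda(I)-\Lambda^*$ and $\partial_I\Lambda$ are $O(\mu)$.

Consider $k\in\mathcal Z\setminus\mathbb Zk^*$ with $|k|\le K$, at the point $(\Lambda(I),I)$.

- If $k'\notin\mathbb Zk^0$, then $|k\cdot\partial_Jh_1|\ge1$.
- Otherwise, subtracting a multiple of $k^*$ gives $k\cdot\partial_Jh_1=k''\cdot\partial_I\mathcal N$ for some integer vector with $0<|k''|\le CK$. The $I$-gradient of this function is $(T(\Lambda^*)+O(\delta))k''$. So its modulus is below $2\delta^3$ only on a fraction $O(\delta)$ of the cube.

There are $O(K^d)$ such vectors. Hence there is $J^*=(\Lambda(I^*),I^*)$ at which all these divisors are at least $2\delta^3$. By (4), they remain at least $\delta^3$ for $|J-J^*|<\delta^{14}$.

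**Step 3: resonant normal form.** Pass to polar coordinates in each pair $(p_i,q_i)$, so that all variables are action-angle variables $(J,\vartheta)$. For a complex parameter $|t|\le\delta^{30-r}$, apply Lemma III.2(b) to $h_1+E_0+tE_1$, with
$$M=\mathbb Zk^*,\qquad\rho=\delta^{14},\qquad\gamma=\delta^3,\qquad\kappa=C\delta^{13}.$$
The correction $g_t$ is holomorphic in $t$ and is $O(\delta^{43})$.

For $t=0$ nothing depends on $\lambda$, so $[E_0]_M+g_0$ is a function of $J$. By Schwarz's lemma, $g_1-g_0=O(\delta^{r+13})$. Using (3), we get at $t=1$
$$\mu^{-1}H=h_2(J)+b\cos\psi+g(J,\psi)+O(\delta^\infty).\tag{5}$$
Here $\psi=k^*\cdot\vartheta+\text{const}$, the constant $b>0$ is of exact order $\delta^r$, and $g=O(\delta^{r+1})$. Also $h_2=h_1+O(\delta^{30})$, so $h_2$ satisfies (4) for $|J-J^*|<\delta^{14}/4$.

**Step 4: the hyperbolic point.** Complete $k^*$ to a basis of $\mathcal Z$, and then to a basis of $\mathbb Z^d$. This gives canonical coordinates $(Y,\psi)$ and $(\Gamma,\varphi)\in\mathbb R^{d-1}\times\mathbb T^{d-1}$, with $Y=\Gamma=0$ at $J^*$. The last angle is cyclic.

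We have $\partial_Yh_2(J^*)=O(\delta^{16})$ and $\mu\,\partial_Y^2h_2=-a+O(\mu)$, where $a=-k^0\cdot h''(\Lambda^*)k^0>0$. So for $|\Gamma|<\delta^{15}$ the equation $\partial_Yh_2=0$ has a solution $Y_0(\Gamma)=O(\delta^{15})$.

Put $Y=Y_0+\sqrt{\mu b}\,y$. For bounded $y$, the integrable part of (5) becomes
$$h_2(Y_0,\Gamma)+b\big(-\tfrac a2y^2+\cos\psi+O(\delta)\big).$$
The bracket has a hyperbolic critical point near $(y,\psi)=(0,\pi)$, depending holomorphically on $\Gamma$. Apply Lemma III.1 there, to arbitrarily high order, and then Remark II.1. The maps involved, and their derivatives, are bounded by fixed powers of $1/\delta$.

Thus, for some $A$ depending only on $r$, we get a hyperbolic pair $(p,q)$ such that
$$\mu^{-1}H=h_3(\Gamma,pq)+O(\delta^\infty)$$
on the complex $\delta^A$-neighbourhood of the real set $\{|\Gamma|\le\delta^{16},\ p=q=0\}$.

On that set the hyperbolic frequency is imaginary, with modulus of exact order $\sqrt{b/\mu}$. Also $h_3(\Gamma,0)=h_2(Y_0(\Gamma),\Gamma)+O(b)$. Its Hessian is the Schur complement of $\partial_Y^2h_2$ in $\partial^2h_2$, up to $O(\delta^{r-30})$. The inverse of a Schur complement is a block of the full inverse. So by (4) this Hessian has a bounded inverse.

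**Step 5: persistence.** Apply Theorem III.1 with
$$P=\{|\Gamma|\le\delta^{16}\},\qquad X(\Gamma)=(\Gamma,0,0,0),\qquad\langle k\rangle=|k|,\qquad\ell=1,$$
and with the lattice of harmonics not involving the cyclic angle.

The real part of $k\cdot\omega$ has gradient at least a constant times the norm of the $\varphi$-components of $k$. The imaginary part is at least $c\sqrt{b/\mu}$ times the hyperbolic component. After enlarging $A$, this gives (K2), and (K1) is clear.

Take $B=16d$, so that $P_\infty$ has positive measure. Finally, make the remainders smaller than $\delta^L$. We obtain rotation-invariant $(d-1)$-tori in $V$ with property (iii). Their quotients are whiskered tori of dimension $d-2=3N-3$. They lie where $|\Lambda-\Lambda^*|+|z|=O(\delta)$. ∎

## Appendix

### 1. Proof of Lemma III.2

Divide the loss of domain into $n+1$ equal parts. Suppose the Hamiltonian is $h+G+g_j+f_j$, where $g_j=[g_j]_M$. Initially $g_0=0$ and $f_0=f$.

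Shifting $\vartheta$ into the complex domain gives $|(f_j)_k|\le e^{-|k|\sigma'/C}|f_j|$ on the next domain. Let $\hat f$ be the sum of the harmonics of $f_j$ with $k\notin M$ and $|k|\le K$. By the condition on $K$, the harmonics with $|k|>K$ contribute at most $\kappa|f_j|$.

Let $\chi$ be the sum of the terms $\hat f_k/(ik\cdot\omega)$, with the sign for which $\{h,\chi\}=-\hat f$. Then
$$|\hat f|+\gamma|\chi|\le C\sigma'^{-d}|f_j|.$$
In case (a), each point of a smaller domain is the centre of a ball of radius $\rho/C$ in the previous one. This is because the maps $\mathcal R_\vartheta$ are uniformly Lipschitz. In case (b), use the three widths separately. In both cases, Cauchy estimates show that the flow $\phi^t$ of $\chi$, for $|t|\le1$, obeys the stated displacement bounds.

Put $g_{j+1}=g_j+[f_j]_M$. The new remainder is the sum of the high harmonics outside $M$ and of
$$(G+g_j+f_j)\circ\phi^1-(G+g_j+f_j)-\int_0^1(\hat f\circ\phi^t-\hat f)\,dt .$$
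No bound on $h$ enters. Since $G$ does not depend on $\lambda$, its contribution is at most $C(|\partial_\Lambda G|+R^{-1}|\partial_wG|)\,|\chi|$. Using $|g_j|\le2|f|$ and the definition of $\kappa$, we get $|f_{j+1}|\le C\kappa|f_j|$.

After $n$ steps the estimates follow. The explicit formula for $\chi$ gives the last assertion. ∎

### 2. Proof of Theorem III.1

We choose exponents $a$, $Q=a+3$ and $L$, in this order. Put $\delta_n=\delta^{Q^n}$ and
$$\rho_n=\delta_n^{A+1},\quad v_n=\delta_n^{4A+4},\quad K_n=\delta_n^{-A-3},\quad\sigma_0=\delta^{A+1},\quad\sigma_{n+1}=\sigma_n-\delta_n^{A+2}.$$
The letter $e$ denotes exponents depending only on $A$, $\ell$ and the dimensions. The letter $e'$ denotes exponents that may also depend on $a$. Neither depends on $L$ or $n$.

At stage $n$ we have the following objects.

- A compact set $P_n$, and a real map $X_n$, holomorphic and bounded by $2\delta^{-A}$ on the $v_n$-neighbourhood of $P_n$.
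- A Hamiltonian $h_n+f_n$ on $U_n=U(\mathcal T_n,\rho_n,\sigma_n)$, where $\mathcal T_n$ is the union of the orbits of $X_n(P_n)$. The map $X_n$ takes values in $U_n$.

They satisfy $|f_n|\le\delta_n^L$, and (K1), (K2) hold with constants worsened by a factor less than $2$. The hypotheses provide stage $0$.

*Removing resonances.* Let $P_{n+1}$ be the set of $t\in P_n$ such that
$$|k\cdot\omega_n(X_n(t))|\ge2\delta_n^a\langle k\rangle\qquad\text{for }k\in\mathcal Z,\ 0<|k|\le K_n .$$
Fix $k$ and a point of $P_n$. By (K2), some directional derivative of order at most $\ell$ of the real or imaginary part of $k\cdot\omega_n\circ X_n/\langle k\rangle$ exceeds $\delta_n^{A+1}$ in modulus. By (K1) and Cauchy's estimate, half of this bound persists on a ball of radius $\delta_n^e$. If the order is $0$ and $a>A+2$, nothing is removed from that ball.

Otherwise we use the elementary inequality (see [19])
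$$\operatorname{meas}\{|g|\le\gamma\}\le C(\gamma/\beta)^{1/j},$$
valid on an interval where $|g^{(j)}|\ge\beta$. Summing over at most $\delta_n^{-e}$ balls and vectors $k$, we get
$$\operatorname{meas}(P_n\setminus P_{n+1})\le\delta_n^{a/\ell-e}\le\delta_n^{B+1}$$
for $a$ large.

*Normalizing.* Let $\mathcal T'$ be the union of the orbits of $X_n(P_{n+1})$, and put $\rho'=\delta_n^{a+2A+2}$. By (K1), Cauchy's estimate and the invariance of $\omega_n$, the divisors above are at least $\delta_n^a$ on $U(\mathcal T',\rho',\sigma_n)$.

Apply Lemma III.2(a) there, with $M=0$, $\sigma'=\delta_n^{A+2}$ and $2Q$ steps. For $L$ large, $\kappa=\delta_n^{L/2}$ is admissible. We get $\Phi_n$ and $h_{n+1}+f_{n+1}$, with
$$|f_{n+1}|\le\delta_{n+1}^L,\qquad|h_{n+1}-h_n|\le2\delta_n^L,\qquad|\Phi_n^{\pm1}-\mathrm{id}|\le\delta_n^{L/2}.$$

Put $X_{n+1}=\pi\circ\Phi_n^{-1}\circ X_n$, where $\pi$ sets the hyperbolic coordinates to zero, and $\pi=\mathrm{id}$ if there are none. Near $P_n$ the map $X_n$ has Lipschitz constant at most $\delta_n^{-5A-5}$. Also $\rho_{n+1}\le\delta_n\rho'$. It follows that $X_{n+1}$ maps the $v_{n+1}$-neighbourhood of $P_{n+1}$ into $U_{n+1}$. Moreover $U_{n+1}\subset U(\mathcal T',\rho'/8,\sigma_{n+1})$.

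By Cauchy's estimate, the quantities in (K1) and (K2) change by at most $\delta_n^{L/2-e'}\langle k\rangle$. For $L$ large this is at most $\delta_n^{A+1}\langle k\rangle$, which closes the induction.

*The limit.* Let $P_\infty=\bigcap P_n$. For $t\in P_\infty$ we have $X_n(t)\to X_\infty(t)$, with error at most $2\delta_n^{L/2}$. Hence the complex orbit
$$\{\mathcal R_\vartheta X_\infty(t):\ |\operatorname{Im}\vartheta|<\sigma_0/2\}$$
lies in every $U_n$, with margin $\rho_n/C$.

For $L$ large, $\Phi_n-\mathrm{id}$ is $\delta_n$-Lipschitz on $U_{n+1}$. So the maps $\Psi_n=\Phi_0\circ\dots\circ\Phi_{n-1}$ are uniformly bi-Lipschitz, and $|\Psi_{n+1}-\Psi_n|\le2\delta_n^{L/2}$ on $U_{n+1}$. By Cauchy's estimate, $\Psi_n$ and $h_n$ converge on that orbit together with their first two derivatives, and $f_n$ tends to zero in the same sense.

The limit $\Psi$ is therefore an analytic embedding of the orbit, with isotropic image. It conjugates the linear flow of frequency $\omega_\infty=\lim\omega_n$ to the Hamiltonian flow. It commutes with the stated rotations because each $\Phi_n$ does.

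For $k\in\mathcal Z\setminus\{0\}$, take the least $n$ with $|k|\le K_n$. Then
$$|k\cdot\omega_\infty|\ge\delta_n^a\ge\min\{\delta^a,\ |k|^{-aQ/(A+3)}\}.$$
This proves (i). Without a hyperbolic pair we have $\Psi_n(X_n(t))=X(t)$ for all $n$, which gives (ii).

With a hyperbolic pair, $h_n$ depends on that pair only through the product $pq$, and the pair vanishes on the orbit. So the limiting linearized flow is the direct sum of a flow on the hyperbolic plane and a flow composed of rotations and a shear. The hyperbolic exponents are non-zero, by the last inequality applied to the hyperbolic unit vector. The limit of $D\Psi_n$ transports this splitting, which gives (iii). ∎

### 3. Proof of Lemma III.3

Call a real point $\nu$ with $\mathfrak d(\nu)\ge\delta$ *regular* if $\max_{|\alpha|\le\ell}|\partial^\alpha g(\nu)|\ge\delta^A$. The numbers $\ell$ and $A$ will be increased a bounded number of times. Write $B(\nu,\rho)$ for complex balls. The function $g$ is holomorphic and bounded on $B(\nu,\delta^2)$, and we use two consequences.

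- If $\nu$ is regular, then by Cauchy's estimate $|g|$ is at least a fixed power of $\delta$ somewhere in $B(\nu,\delta^4)$.
- If $|g|\ge\delta^{A'}$ somewhere in $B(\nu,\delta^3)$, then $\nu$ is regular. Indeed, the Taylor terms of order greater than $\ell$ contribute only $O(\delta^{\ell+1})$ there.

Put $a=\theta/(4\ell_0)$ and $\beta=a/(10N)$.

*Points with $\mathfrak d(\nu)\ge\delta^a$ are regular.* Here $g$ is holomorphic and bounded on $B(\nu,\delta^{2a})$. Somewhere in $B(\nu,\delta^{3a})$ we have $|g^0|\ge c\,\delta^{3\theta/4}$, hence $|g|\ge\delta^\theta$. The same Taylor argument applies.

*Moving away from the resonances.* Suppose that $\delta\le\mathfrak d(\nu)<\delta^a$. For $j=0,\dots,N$, let $E_j$ be the span of the integer vectors with
$$0<|k|\le K,\qquad|k\cdot\nu|\le\mathfrak d(\nu)\,\delta^{-3\beta j}.$$
These spaces are non-zero and increasing, so $E_j=E_{j+1}$ for some $j<N$. Put $u=\mathfrak d(\nu)\delta^{-3\beta j}$, and let $\nu^\perp$ be the orthogonal projection of $\nu$ on $E_j$. The Gram determinant of independent integer vectors is at least $1$, so $|\nu^\perp|\le K^Cu$.

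Consider
$$\nu(\tau)=\nu+(\tau-1)\nu^\perp,\qquad\delta^\beta\le|\tau|\le\delta^{-2\beta}.$$
This curve stays within $\delta^{a/2}$ of $\nu$. Let $0<|k|\le K$.

- If $k\in E_j$, then $k\cdot\nu(\tau)=\tau\,k\cdot\nu$.
- If $k\notin E_j=E_{j+1}$, then $|k\cdot\nu|>u\delta^{-3\beta}$, and so $|k\cdot\nu(\tau)|\ge\frac12u\delta^{-3\beta}$.

Hence $\mathfrak d(\nu(\tau))\ge\delta^{1+\beta}$ on the whole annulus. At $\tau_0=\delta^{-\beta}$, the real point $\nu'=\nu(\tau_0)$ satisfies
$$\mathfrak d(\nu')\ge\delta^{-\beta}\mathfrak d(\nu).\tag{6}$$

*If $\nu'$ is regular, so is $\nu$.* Choose $y$ with $|y|\le\delta^4$ and $|g(\nu'+y)|\ge\delta^{A_1}$. The function $\phi(\tau)=g(\nu(\tau)+y)$ is holomorphic and bounded on the annulus, because $\beta<\theta$. Take an integer $n>A_1/\beta$, and apply the maximum principle to
$$\phi(\tau)\Big(\frac{\tau^2}{(\tau-1)^3}\Big)^n$$
on the annulus with the disc $|\tau-1|<\delta^4$ removed.

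On both boundary circles of the annulus this function is $O(\delta^{2\beta n})$. At $\tau_0$ its modulus is at least $\delta^{A_1+\beta n}$, which is larger. So the maximum is attained on the small circle, and
$$|\phi|\ge c\,\delta^{A_1+\beta n+12n}$$
somewhere on it. The corresponding point $\nu(\tau)+y$ lies in $B(\nu,\delta^3)$. Therefore $\nu$ is regular.

By (6), at most $1/\beta$ such moves lead from any $\nu\in\mathcal O'$ with $\mathfrak d(\nu)\ge\delta$ to a point with $\mathfrak d\ge\delta^a$. For small $\delta$ they all take place in a fixed compact subset of $\mathcal O$. Going back along these moves proves the lemma. ∎
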